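\documentclass{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath}
\usepackage{amssymb}
\usepackage{amsthm}
\usepackage[a4paper]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{defn}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Cl}{Cl}

\title{Fermat's Equation over Cyclotomic Fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Fermat's equation of prime exponent $p$ has no non-trivial solutions in the $p$-th cyclotomic field when $p$ is regular, and the problem is open for irregular $p$. For every sufficiently large prime, with no hypothesis on the class group, we show that any solution lies, up to roots of unity, in a subfield of index at least 3. In particular, Fermat's Last Theorem with exponent $p$ holds over the real cyclotomic field when $(p-1)/2$ is a large prime. We also reduce the remaining cases to a weak bound on the ranks of the Fermat quotient Jacobians.
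\end{abstract}

\maketitle

\section{Introduction}
Let $p \geq 5$ be a prime, let $K = \Q(\mu_p)$, and let $K^+$ be the maximal real subfield of $K$. By a \emph{solution} we mean a pair $(x, y) \in K^2$ with
$$x^p + y^p = 1, \qquad xy \neq 0.$$
It is expected that there are none. For regular $p$ this is Kummer's theorem, in the form given by Hilbert \cite{Hil}. For irregular $p$, the theorem of Wiles \cite{Wil, TW} excludes rational solutions, but the question over $K$ remains open. Kolyvagin \cite{Kol95, Kol99} extended several of the classical cyclotomic criteria to solutions in $K$. A second approach, through the Jacobian of the Fermat curve, was developed by Faddeev \cite{Fad}, Gross and Rohrlich \cite{GR}, McCallum \cite{McC}, and McCallum and Tzermias \cite{MT}. The non-existence results from both approaches depend on arithmetic conditions on $p$. To our knowledge, it was not known for all large $p$ that a solution must lie in a proper subfield of $K$.

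Multiplying $x$ or $y$ by a $p$-th root of unity gives another solution, so the natural field to attach to $(x,y)$ is $\Q(t)$, where $t = x^p$. As $[K : \Q(t)]$ is prime to $p$, taking norms shows that $t$ and $1-t$ are $p$-th powers in $\Q(t)$. Thus $\Q(t)$ is the smallest field containing the solution up to roots of unity. Our main result excludes the two largest possibilities.

\begin{theorem}\label{main}
Let $p$ be a sufficiently large prime. Then every solution satisfies $[K : \Q(x^p)] \geq 3$. In other words, $x^p$ generates neither $K$ nor $K^+$.
\end{theorem}

When $K$ has few subfields, this answers the question over $K^+$ completely.

\begin{corollary}\label{safe}
Let $p$ be a sufficiently large prime such that $(p-1)/2$ is prime. Then there are no solutions with $x, y \in K^+$, and any solution in $K$ lies in $\Q(\sqrt{-p})$ up to roots of unity.
\end{corollary}

Theorem \ref{main} comes from a sharper statement about the $j$-invariant of the Frey curve,
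$$j = 2^8 \frac{(t^2 - t + 1)^3}{t^2(1-t)^2}.$$
Let $\gamma$ be the $p$-rank of the minus part of the class group of $K$, and put $\eta = \log\log p / \log p$.

\begin{theorem}\label{degree}
Let $p$ be a sufficiently large prime. Then every solution satisfies
$$[\Q(j) : \Q] \leq (1 + O(\eta)) \left( \frac{p}{24} + \frac{\gamma}{3} \right).$$
In particular, $[K : \Q(j)] \geq 8$.
\end{theorem}

The reason is that the Galois conjugates of a solution generate more of certain Mordell--Weil groups than descent allows. For $1 \leq s \leq p-2$, let $J_s$ be the Jacobian of the curve $W^p = T(1-T)^s$, and let $r_s$ be the rank of $J_s(\Q)$.

\begin{theorem}\label{rank}
Let $p$ be a sufficiently large prime. Suppose there is a solution, and put $m = 6[\Q(j) : \Q]$. Then
$$\frac{1}{p} \sum_{s=1}^{p-2} \max(0, m - r_s) \ll \eta m.$$
\end{theorem}

We do not settle the whole problem over $K$, because the descent bound for $r_s$ has size $p$ and is too weak for solutions of small degree. However, Theorem \ref{rank} holds in every degree, and it shows that a modest amount of information on the ranks would be enough.

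\begin{corollary}\label{cond}
There is an absolute constant $A$ with the following property. If $p$ is sufficiently large and $r_s \leq 5$ for more than $A \eta p$ values of $s$, then there are no solutions in $K$.
\end{corollary}

Producing more independent points than the rank permits is the method of Demjanenko and Manin \cite{Dem, Man}, and the separation of points of equal height goes back to Mumford \cite{Mum}. Garcia-Fritz and Pasten \cite{GFP} apply Mumford's inequality to an orbit under the automorphism group of a curve. Here we use an orbit under the Galois group, and we need linear independence for about $p$ points, uniformly in $p$. We obtain this on average over the quotients of the Fermat curve.

\subsection{Outline}
Section \ref{sec:height} bounds the height of a solution from below. Section \ref{sec:local} estimates, at each place, the function attached to a linear relation between the conjugates of a solution. Section \ref{sec:gcd} controls the places at which two conjugates are close. These are combined in Section \ref{sec:lower} to prove Theorem \ref{rank} and Corollary \ref{cond}. Section \ref{sec:upper} carries out the descent and proves the remaining statements.

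\subsection{Conventions}
The prime $p$ is always sufficiently large, and all implied constants are absolute. We regard $K$ as a subfield of $\C$, so that elements of $\mu_p$ can also serve as complex scalars. For a place $v$ of $K$, the absolute value $|\cdot|_v$ extends the usual one on $\Q$, and $n_v = [K_v : \Q_v]/(p-1)$. The absolute logarithmic height is $h$. For $c \in \C^m$ we write $\|c\|_1 = \sum_i |c_i|$.

\section{The height of a solution}\label{sec:height}
Fix a solution $(x,y)$ and put $H = h(1 : x : y)$. The group $S_3$ acts on solutions by permuting the coordinates of $(x : y : -1)$. This preserves $H$, and it acts on $t$ through the group generated by $t \mapsto 1-t$ and $t \mapsto 1/t$.

\begin{lemma}\label{height}
We have $H \geq \frac{1}{7} \log p$.
\end{lemma}
\begin{proof}
Suppose first that $x$ or $y$ is not a unit at some prime $\mathfrak{q} \nmid p$. After applying an element of $S_3$, we may assume that $y$ has positive valuation at $\mathfrak{q}$ and that $x$ is a unit there. We have $\prod_{\zeta \in \mu_p} (x - \zeta) = -y^p$, and at most one factor is divisible by $\mathfrak{q}$. Hence $\mathfrak{q}^p$ divides some $x - \zeta$. The norm of $\mathfrak{q}$ is $1$ modulo $p$, so
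$$H + \log 2 \geq h(x - \zeta) \geq \frac{p}{p-1} \log N\mathfrak{q} \geq \log p.$$

Otherwise, $x$ and $y$ are units away from $p$. Then $\bar{x}/x$ and $\bar{y}/y$ are units with all absolute values 1, so they lie in $\pm\mu_p$. This gives $\bar{t} = \pm t$ and $1 - \bar{t} = \pm(1-t)$, which forces $\bar{t} = t$. We may therefore take $x, y \in K^+$. The $S_3$-orbit of any real number other than 0 and 1 meets $[1/2, 1)$. After applying an element of $S_3$, we may then assume $t \in [1/2, 1)$ at a sixth or more of the real places of $K^+$. At these places $0 < 1 - x \leq 1 - 2^{-1/p} < 1/p$. Hence $H + \log 2 \geq h(1-x) \geq \frac{1}{6}\log p$.
\end{proof}

Let $t_1, \dots, t_m$ be the distinct elements of the orbit of $t$ under $\Gal(K/\Q) \times S_3$. Each comes from a solution $(x_i, y_i)$ of height $H$, which we fix. A point with non-trivial stabiliser in $S_3$ is $-1$, $2$, $1/2$ or a primitive sixth root of unity. None of these occurs, since $h(1 : t_i : 1-t_i) = pH > \log 2$. The fibres of $t \mapsto j$ are the $S_3$-orbits, so
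$$m = 6[\Q(j) : \Q] < 6p.$$

\section{Local estimates}\label{sec:local}
In this section, fix integers $0 < a, b < p$ with $a + b \neq p$. Let $C = C_{a,b}$ be the smooth projective model of
$$W^p = T^a (1-T)^b,$$
on which $\zeta \in \mu_p$ acts by $W \mapsto \zeta W$. The solutions give points $P_i = (t_i, x_i^a y_i^b) \in C(K)$. We form the degree zero divisors with complex coefficients
$$D_i = \sum_{\zeta \in \mu_p} \zeta \cdot [\zeta P_i].$$

\begin{defn}
The \emph{relation space} $\mathcal{R}_{a,b}$ is the set of $c \in \C^m$ such that $\sum_i c_i D_i$ is zero in $\mathrm{Jac}(C)(K) \otimes \C$.
\end{defn}

Let $c \in \mathcal{R}_{a,b}$. There is an element $\Phi = \sum_n f_n \otimes z_n$ of $K(C)^\times \otimes \C$ with divisor $-\sum_i c_i D_i$. Pulling this divisor back by $\zeta$ multiplies it by the scalar $\zeta$. By projecting to an eigenspace, we may assume the same is true of $\Phi$. For each place $v$, put
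$$u_v = \sum_n z_n \log |f_n|_v.$$
This is a complex-valued function on the Riemann surface or Berkovich curve attached to $C$ at $v$, and it extends continuously to the complement of the points $\zeta P_i$. It satisfies $u_v(\zeta Q) = \zeta u_v(Q)$, and $u_v + c_i \zeta \log|T - t_i|_v$ is continuous at $\zeta P_i$.

We will approximate $u_v$ by explicit functions. This amounts to estimating N\'eron's local pairings, although we will not need that formalism. Put $\rho_v(T) = \min(|T|_v, |1-T|_v)$ and $R_{i,v} = \epsilon_v \rho_v(t_i)$, where $\epsilon_v = 1/2$ for $v \mid \infty$, $\epsilon_v = p^{-2}$ for $v \mid p$, and $\epsilon_v = 1$ otherwise. For $|z|_v < \epsilon_v$, the binomial series for $(1+z)^{1/p}$ converges and
\begin{equation}\label{binom}
|(1+z)^{1/p} - 1|_v \leq |z|_v / \epsilon_v.
\end{equation}
The part of $C$ above the disc $|T - t_i|_v < R_{i,v}$ is therefore the disjoint union of the $p$ sheets
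$$W = \zeta \left( x_i \left( \frac{T}{t_i} \right)^{1/p} \right)^a \left( y_i \left( \frac{1-T}{1-t_i} \right)^{1/p} \right)^b, \qquad \zeta \in \mu_p.$$
Let $\phi_{i,v}$ equal $\zeta \log (R_{i,v} / |T - t_i|_v)$ on the sheet labelled $\zeta$, and zero outside these sheets. Then $u_v - \sum_i c_i \phi_{i,v}$ is continuous on the whole curve.

\begin{lemma}\label{finite}
If $v$ is finite, then $|u_v - \sum_i c_i \phi_{i,v}| \leq \|c\|_1 \log(1/\epsilon_v)$.
\end{lemma}
\begin{proof}
We work on the Berkovich curve over $\C_v$ and drop $v$ from the notation; see \cite{Thu} for the potential theory. Let $\Gamma$ be the convex hull of $0, 1, \infty$ in the Berkovich line, and let $\Sigma$ be its preimage in $C$. At a type 2 point of $\Gamma$, the rescaled reduction of $T^a(1-T)^b$ is, in a suitable coordinate, one of $z^a$, $z^b$, $z^{a+b}$ and $z^a(1-z)^b$. None is a $p$-th power, so the point has a single preimage. This preimage is fixed by $\mu_p$, so $u$ vanishes there. As $|u|$ descends to a continuous function near $\Gamma$, it follows that $u = 0$ on $\Sigma$.

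Put $\Lambda_i = \log^+ (\rho(t_i) / |T - t_i|)$. The disc $|T - t_i| < \rho(t_i)$ is a connected component of the complement of $\Gamma$. Hence $\Lambda_i$ vanishes on $\Sigma$, and it is harmonic away from $\Sigma$ and the points $\zeta P_i$. Consider
$$U = \re u - \sum_i |c_i| \Lambda_i + \sum_i \big( |c_i \phi_i| - \re (c_i \phi_i) \big).$$
On each sheet, the $i$-th term of the last sum is a non-negative multiple of $\log(R_i / |T - t_i|)$, and elsewhere it is zero. It is therefore subharmonic away from the points $\zeta P_i$. At these points the logarithmic singularities in $U$ cancel, and $U$ is locally constant. So $U$ is continuous, subharmonic outside $\Sigma$, and zero on $\Sigma$. The maximum principle gives $U \leq 0$, that is,
$$\re \Big( u - \sum_i c_i \phi_i \Big) \leq \sum_i |c_i| (\Lambda_i - |\phi_i|) \leq \|c\|_1 \log(1/\epsilon).$$
The lemma follows on multiplying $c$ and $\Phi$ by complex numbers of modulus 1.
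\end{proof}

At the infinite places, the estimate depends on the monodromy of the cover. Suppose $v$ is induced by $\sigma : K \to \C$, and define $l$ by $\sigma^{-1}(\zeta) = \zeta^l$. Let $\kappa_v$ be the least distance from one of $la/p$, $lb/p$, $l(a+b)/p$ to an integer.

\begin{lemma}\label{infinite}
If $v$ is infinite, then $|u_v - \sum_i c_i \phi_{i,v}| \ll \|c\|_1 / \kappa_v$.
\end{lemma}
\begin{proof}
We again drop $v$. Fix a smooth function $\theta$ on $(0, \infty)$ with $\theta(r) = -\log r$ for $r \leq 1/2$ and $\theta(r) = 0$ for $r \geq 3/4$. Define $\tilde{\phi}_i$ in the same way as $\phi_i$, but with the value $\zeta \theta(|T - t_i| / R_i)$ on the sheet labelled $\zeta$. Then $\phi_i - \tilde{\phi}_i = O(1)$, so it suffices to bound
$$\psi = u - \sum_i c_i \tilde{\phi}_i.$$
This function is smooth on the compact Riemann surface and satisfies $\psi(\zeta Q) = \zeta \psi(Q)$. Taking derivatives in the coordinate $T$, the quantities $|\psi|$, $|\nabla \psi|$ and $|\Delta \psi|$ descend to $\C \setminus \{0, 1\}$. Put $E = \int_{\C} |\nabla \psi|^2$, which is finite by conformal invariance. For $z \neq 0, 1$, let $B(z)$ be the disc with centre $z$ and radius $\rho(z)/2$, and let $\mu(z)$ be the mean of $|\psi|$ over $B(z)$.

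We first show that
\begin{equation}\label{mean}
\mu(z) \ll (E/\kappa)^{1/2}.
\end{equation}
By symmetry, assume $\rho(z) = |z|$. Write $T = e^{\tau + i\vartheta}$ and $F(\tau) = \int_0^{2\pi} |\psi|^2 \, d\vartheta$. For $\tau \neq 0$, continuing around the circle $|T| = e^\tau$ multiplies $\psi$ by $e^{2\pi i la/p}$ or by $e^{2\pi i l(a+b)/p}$. Expanding in a Fourier series gives $\int_0^{2\pi} |\partial_\vartheta \psi|^2 \, d\vartheta \geq \kappa^2 F(\tau)$, and so $\int F \, d\tau \leq E/\kappa^2$. As $\psi$ vanishes at the point above 0, we have $F(\tau) \to 0$ as $\tau \to -\infty$. By Cauchy--Schwarz,
$$\sup F \leq 2 \iint |\psi| \, |\partial_\tau \psi| \, d\tau \, d\vartheta \leq 2E/\kappa.$$
The disc $B(z)$ lies in the annulus $|z|/2 < |T| < 3|z|/2$, so \eqref{mean} follows.

Next, $u$ is harmonic away from its singularities, so $|\Delta \psi| \ll \sum_i |c_i| R_i^{-2} \mathbf{1}_{B(t_i)}$. Green's identity on the compact surface and \eqref{mean} give
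$$E \leq \int_{\C} |\psi| \, |\Delta \psi| \ll \sum_i |c_i| \mu(t_i) \ll \|c\|_1 (E/\kappa)^{1/2}.$$
Hence $E \ll \|c\|_1^2 / \kappa$, and $\mu(z) \ll \|c\|_1/\kappa$ for every $z$.

Finally, $\rho \leq 3R_i$ on $B(t_i)$, so $|\Delta \psi| \ll \|c\|_1 / \rho^2$ everywhere. On $B(z)$ we have $\rho \geq \rho(z)/2$. The mean value inequality on a sheet above $B(z)$ now gives
$$|\psi(z)| \leq \mu(z) + \rho(z)^2 \sup_{B(z)} |\Delta \psi| \ll \|c\|_1/\kappa. \qedhere$$
\end{proof}

We add these estimates using the product formula. Define an $m \times m$ matrix $M = M^{a,b}$ by $M_{kk} = 0$ and
$$M_{ki} = \sum_v n_v \phi_{i,v}(P_k) \qquad (i \neq k).$$

\begin{proposition}\label{eigen}
For every $c \in \mathcal{R}_{a,b}$ and every $k$, we have $|pH c_k - (Mc)_k| \ll \|c\|_1 \log p$.
\end{proposition}
\begin{proof}
Let $f_n^* \in K^\times$ be the leading coefficient of $f_n$ at $P_k$ in the parameter $T - t_k$. The value of $u_v - \sum_i c_i \phi_{i,v}$ at $P_k$ is
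\begin{equation}\label{value}
\sum_n z_n \log|f_n^*|_v - c_k \log R_{k,v} - \sum_{i \neq k} c_i \phi_{i,v}(P_k).
\end{equation}
Multiply by $n_v$ and sum over $v$. The first term contributes zero. Applying the product formula to $t_k(1-t_k)$ gives
$$\sum_v n_v \log \rho_v(t_k) = -h(t_k : 1 - t_k) = -pH + O(1),$$
so the second term contributes $c_k (pH + O(\log p))$. The third contributes $-(Mc)_k$.

On the other hand, Lemmas \ref{finite} and \ref{infinite} bound the weighted sum of \eqref{value} by a constant multiple of $\|c\|_1 (\log p + \sum_{v \mid \infty} n_v / \kappa_v)$. As $v$ runs over the infinite places, $l$ runs over $(\Z/p)^\times / \pm 1$. Hence
$$\sum_{v \mid \infty} \frac{n_v}{\kappa_v} \leq \frac{6}{p-1} \sum_{l=1}^{(p-1)/2} \frac{p}{l} \ll \log p. \qedhere$$
\end{proof}

\section{Congruences between conjugates}\label{sec:gcd}
The aim of this section is to show that $M^{a,b}$ is small on average over $(a,b)$. We first write its entries as Fourier coefficients on $\mu_p^2$.

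Fix $i \neq k$, and put $\alpha = x_k/x_i$ and $\beta = y_k/y_i$. Each has height at most $2H$, and $\alpha^p \neq 1$. Let $\ell_v = \log^+ (R_{i,v} / |t_k - t_i|_v)$. When $\ell_v > 0$, define $g_v = (\zeta_1, \zeta_2) \in \mu_p^2$ by the equations
$$\alpha = \zeta_1 \left( \frac{t_k}{t_i} \right)^{1/p}, \qquad \beta = \zeta_2 \left( \frac{1-t_k}{1-t_i} \right)^{1/p}$$
in $K_v$, with the roots given by the binomial series. By \eqref{binom},
\begin{equation}\label{close}
\max(|\alpha - \zeta_1|_v, |\beta - \zeta_2|_v) \leq e^{-\ell_v}.
\end{equation}
For $g \in \mu_p^2$, let $\delta(g) = \delta_{ki}(g)$ be the sum of $n_v \ell_v$ over the places with $\ell_v > 0$ and $g_v = g$. These non-negative numbers do not depend on $(a,b)$, and
\begin{equation}\label{fourier}
M^{a,b}_{ki} = \sum_{(\zeta_1, \zeta_2) \in \mu_p^2} \zeta_1^a \zeta_2^b \, \delta_{ki}(\zeta_1, \zeta_2).
\end{equation}
As $\ell_v \leq \log^+ |\alpha^p - 1|_v^{-1}$, their total satisfies
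\begin{equation}\label{total}
\sum_g \delta(g) \leq h(\alpha^p - 1) \leq 3pH.
\end{equation}

We need to know that this total is spread over many more than $p$ elements $g$. The tool is Liouville's inequality, in the following form.

\begin{lemma}\label{liouville}
Let $S \subset \mu_p^2$ have $N \geq 1$ elements. Suppose some $f \in \C[X, Y]$ of degree at most $d$ vanishes on $S$ but not at $(\alpha, \beta)$. Then
$$\sum_{g \in S} \delta(g) \leq 4dH + \log(d \, (N+1)!).$$
\end{lemma}
\begin{proof}
Vanishing on $S$ imposes $N$ linear conditions with coefficients in $\mu_p$. By Cramer's rule, the space of solutions is spanned by polynomials with at most $N+1$ terms, whose coefficients lie in $\Z[\mu_p]$ and have all conjugates of modulus at most $N!$. We may take $f$ to be one of these.

Put $A_v = \max(1, |\alpha|_v, |\beta|_v)^d$ for finite $v$, and multiply this expression by $d\,(N+1)!$ to define $A_v$ for infinite $v$. Then $|f(\alpha, \beta)|_v \leq A_v$ at every place. If $\ell_v > 0$ and $g_v \in S$, then \eqref{close} gives
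$$|f(\alpha, \beta)|_v = |f(\alpha, \beta) - f(g_v)|_v \leq A_v e^{-\ell_v}.$$
Now apply the product formula to $f(\alpha, \beta)$ and use $h(1 : \alpha : \beta) \leq 4H$.
\end{proof}

To construct $f$, we use a theorem of Beukers and Smyth \cite{BS}. A plane curve whose Newton polygon has area $V$ contains at most $22V$ points with both coordinates roots of unity, unless it has a component $X^e Y^{e'} = \omega$ with $\omega$ a root of unity. For a curve of degree $d$, the bound is at most $11d^2$.

\begin{defn}
Put $L = \lceil \log p \rceil$. The pair $(i,k)$ is \emph{exceptional} if $\alpha^e \beta^{e'}$ is a root of unity for some integers $e, e'$, not both zero, with $|e|, |e'| \leq 2L$.
\end{defn}

\begin{lemma}\label{interp}
Suppose $(i,k)$ is not exceptional, and let $S \subset \mu_p^2$ have $L^2$ elements. Then some polynomial of degree at most $24L$ vanishes on $S$ but not at $(\alpha, \beta)$.
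\end{lemma}
\begin{proof}
Counting dimensions, there is a curve of degree at most $2L$ through $S$. Let $Z \subset \mathbb{P}^2$ be one of its irreducible components, of degree $d$. It suffices to find a polynomial of degree at most $12d$ which vanishes on $Z \cap S$ but not at $(\alpha, \beta)$, since we can then multiply over the components. If $(\alpha, \beta) \notin Z$, we take the equation of $Z$.

Otherwise, as the pair is not exceptional, $Z$ is not of the form $X^e Y^{e'} = \omega$ and $(\alpha, \beta) \notin S$. The set $S' = (Z \cap S) \cup \{(\alpha, \beta)\}$ therefore has at most $11d^2 + 1$ elements. Let $\mathcal{I}$ be its ideal sheaf on $Z$. By duality, $H^1(Z, \mathcal{I}(12d))$ is dual to $\mathrm{Hom}(\mathcal{I}(12d), \mathcal{O}_Z(d-3))$. A non-zero homomorphism would be injective with cokernel of finite length. Comparing Euler characteristics would then give $12d^2 - \#S' \leq d(d-3)$, which is false. So this $H^1$ vanishes, and sections of $\mathcal{O}_Z(12d)$ take arbitrary values on $S'$. Every such section is the restriction of a form of degree $12d$.
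\end{proof}

Write $\|M\|^2$ for the sum of the squared moduli of the entries of a matrix $M$.

\begin{proposition}\label{average}
We have $\sum_{a,b} \|M^{a,b}\|^2 \ll \eta m p^4 H^2$.
\end{proposition}
\begin{proof}
Suppose first that $(i,k)$ is not exceptional. Let $\Theta$ be the sum of the $L^2$ largest values of $\delta$. Lemmas \ref{liouville} and \ref{interp} give $\Theta \ll LH + L^2 \log L$. Since $L \ll H$ by Lemma \ref{height}, this is $O(HL \log L)$. Every other value of $\delta$ is at most $\Theta/L^2$, so \eqref{total} gives
$$\sum_g \delta(g)^2 \leq \Theta^2 + 3pH \frac{\Theta}{L^2} \ll \eta p H^2.$$

For an arbitrary pair, Lemma \ref{liouville} with $f = X - \zeta_1$ shows that $\delta(\zeta_1, \zeta_2) \leq 5H$. Hence $\sum_g \delta(g)^2 \leq 15pH^2$. If $(i,k)$ is exceptional, then raising the relation to the power $2p$ shows that $T^{2e}(1-T)^{2e'}$ takes the same value at $t_i$ and $t_k$. There are $O(L^2)$ such functions, each non-constant and of degree $O(L)$. So for each $i$ there are $O(L^3)$ exceptional pairs $(i,k)$.

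By \eqref{fourier} and Parseval's identity,
$$\sum_{a,b} \|M^{a,b}\|^2 \leq p^2 \sum_{i \neq k} \sum_g \delta_{ki}(g)^2 \ll p^2 \cdot m (\eta m + L^3) p H^2.$$
The result follows as $m < 6p$.
\end{proof}

\section{A lower bound for the ranks}\label{sec:lower}
We now combine the previous two sections to show that the relation spaces are usually small.

\begin{proof}[Proof of Theorem \ref{rank}]
If $b \equiv as \pmod p$, then $C_{a,b}$ is isomorphic over $\Q$ to $C_{1,s}$. Let $J$ be its Jacobian. The quotient of $C_{a,b}$ by $\mu_p$ is $\mathbb{P}^1$, so the action of $\mu_p$ makes $J(K) \otimes \Q$ a $K$-vector space. The group $\Gal(K/\Q)$ acts semilinearly with invariants $J(\Q) \otimes \Q$, so by Galois descent this space has dimension $r_s$. Each non-trivial eigenspace of $\mu_p$ on $J(K) \otimes \C$ therefore has dimension $r_s$. The classes of the $D_i$ all lie in one of these, which gives
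\begin{equation}\label{dimlower}
\dim \mathcal{R}_{a,b} \geq \max(0, m - r_s).
\end{equation}

By Proposition \ref{eigen}, the functional $c \mapsto pHc_k - (M^{a,b}c)_k$ on $\mathcal{R}_{a,b}$ has norm $O(\log p)$ with respect to $\|\cdot\|_1$. By Hahn--Banach, it extends to $\C^m$ with the same norm. Taking these extensions as rows, we obtain a matrix $M'$ with entries $O(\log p)$ such that $M^{a,b} + M'$ acts on $\mathcal{R}_{a,b}$ as multiplication by $pH$. Evaluating on an orthonormal basis of $\mathcal{R}_{a,b}$ gives
$$(pH)^2 \dim \mathcal{R}_{a,b} \leq \|M^{a,b} + M'\|^2 \ll \|M^{a,b}\|^2 + m^2 (\log p)^2.$$

We sum this over $(a,b)$. Each $s$ arises from $p-1$ pairs, so \eqref{dimlower}, Proposition \ref{average} and Lemma \ref{height} give
$$(p-1) \sum_s \max(0, m - r_s) \ll \eta m p^2 + m^2 \ll \eta m p^2. \qedhere$$
\end{proof}

\begin{proof}[Proof of Corollary \ref{cond}]
Any solution has $m \geq 6$, so each $s$ with $r_s \leq 5$ contributes at least $m/6$ to the sum in Theorem \ref{rank}. If a solution exists, there are therefore $O(\eta p)$ such $s$.
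\end{proof}

\section{An upper bound for the ranks}\label{sec:upper}
It remains to bound $r_s$ from above. We use Faddeev's descent \cite{Fad} (see also \cite{MT}), arranged so that only the minus part of the class group appears. The next lemma gives the part of his local computation that we need, and we include a proof.

\begin{lemma}\label{localdescent}
Let $F/\Q_p$ be a finite extension with ring of integers $\mathcal{O}$, and let $I$ be the ideal of elements with $|z| \leq |p|^{1/2}$. If $z, w \in F^\times$ satisfy $w^p = z(1-z)^s$, then $z \in F^{\times p}(1 + I)$.
\end{lemma}
\begin{proof}
Let $\mathcal{O}_0$ be the ring of integers of the maximal unramified subextension of $F$. The $p$-th powers in $\mathcal{O}/I$ form a subring containing the image of $\mathcal{O}_0$. Hence, if $\xi$ lies in the maximal ideal and is a $p$-th power modulo $I$, then $g(\xi) \in F^{\times p}(1+I)$ for every $g \in \mathcal{O}_0[[Y]]^\times$.

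Put $f = T(1-T)^s$. Apart from 0, 1 and $\infty$, its only critical point modulo $p$ is $1/(s+1)$, and this is non-degenerate. In each of three cases we choose a parameter $Y$ on the residue disc of $z$, and write $\xi$ for its value at $z$.

Suppose $z$ reduces to 0, 1 or $\infty$. We can choose $Y$ over $\Z_p$ with $f = \pm Y^e$, where $e$ is $1$, $s$ or $-(s+1)$. As $e$ is prime to $p$, we have $\xi \in F^{\times p}$. The function $T$ is a power of $Y$ times a unit of $\Z_p[[Y]]$, so the claim follows.

Suppose $z$ is congruent to some $z_0 \in \mathcal{O}_0$ which does not reduce to 0, 1 or $1/(s+1)$. Take $Y = f - f(z_0)$, so that $T \in \mathcal{O}_0[[Y]]^\times$. Then $\xi = w^p - f(z_0)$ is a $p$-th power modulo $p$, and the claim follows again.

Finally, suppose $z$ is congruent to $z_0 = 1/(s+1)$. We can choose $Y$ with $f - f(z_0) = uY^2$ for some $u \in \Z_p^\times$, and then $T \in \Z_p[[Y]]^\times$. It suffices to show that $\xi$ is a $p$-th power modulo $I$, and we may assume $\xi \notin I$. We have $\xi^2 \equiv \nu^p \pmod p$ for some $\nu \in \mathcal{O}$. Hence
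$$\xi = (\xi^2)^{(p+1)/2} \xi^{-p} = (\nu^{(p+1)/2} / \xi)^p (1 + \varepsilon), \qquad |\varepsilon| \leq |p/\xi^2| < 1.$$
So $\xi$ is a $p$-th power modulo $p/\xi$, which lies in $I$.
\end{proof}

\begin{proposition}\label{upper}
For every $s$, we have $r_s \leq (p+3)/4 + 2\gamma$.
\end{proposition}
\begin{proof}
Let $\lambda = 1 - \zeta$ for a generator $\zeta$ of $\mu_p$. The kernel of $\lambda$ on $J_s$, which is also the kernel of the dual isogeny, is generated by the difference of the points above $T = 0$ and $T = \infty$. The divisor of $T$ is $p$ times this difference. The Kummer map is therefore an injection
$$J_s(K) / \lambda J_s(K) \to K^\times / K^{\times p},$$
given by evaluating $T$ on $K$-rational divisors of degree zero which avoid the points above $0, 1, \infty$; see \cite{Fad, Sch}. As $J_s(K)$ has rank $r_s$ over $\Z[\mu_p]$, the source has dimension at least $r_s$ over $\mathbb{F}_p$.

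Let $V \subset K^\times / K^{\times p}$ consist of the classes whose valuations are all divisible by $p$. Let $U^{n}$ denote the group of units of $K_\lambda$ which are $1$ modulo $\lambda^n$, and let $V_0 \subset V$ consist of the classes which lie locally in $K_\lambda^{\times p} U^{(p-1)/2}$. If $w^p = z(1-z)^s \neq 0$ in a number field, then every valuation of $z$ is divisible by $p$. By this observation and Lemma \ref{localdescent}, taking norms shows that the image of the Kummer map lies in $V_0$. It remains to bound $\dim V_0$.

We decompose under $\Gal(K/\Q)$, writing a superscript $(i)$ for the eigenspace of the $i$-th power of the cyclotomic character. Let $\gamma_i$ be the $p$-rank of the $i$-th eigenspace of the $p$-part of $\Cl(K)$. Then $\gamma_0 = \gamma_1 = 0$, and the reflection theorem gives $\gamma_i \leq \gamma_{p-i}$ for even $i$ \cite[Proposition 6.16 and Theorem 10.9]{Was}. There is an exact sequence
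$$0 \to \mathcal{O}_K^\times / \mathcal{O}_K^{\times p} \to V \to \Cl(K)[p] \to 0,$$
in which the units contribute one dimension for each of $i = 1$ and $i = 2, 4, \dots, p-3$.

For $(p-1)/2 \leq i \leq p$ we use $V_0^{(i)} \subset V^{(i)}$. These eigenspaces have total dimension at most
$$\frac{p+3}{4} + \sum_{i = (p-1)/2}^{p-2} \gamma_i.$$
Now let $2 \leq i \leq (p-3)/2$. The Galois group acts on $U^n/U^{n+1}$ by the $n$-th power of the cyclotomic character, and $U^{p+1} \subset K_\lambda^{\times p}$. So every element of $V_0^{(i)}$ is a $p$-th power in $K_\lambda$, and its $p$-th root generates an unramified extension of $K$. Kummer theory and class field theory give $\dim V_0^{(i)} \leq \gamma_{p-i}$.

In the sum of these bounds, each pair $\{i, p-i\}$ with $2 \leq i \leq (p-1)/2$ contributes two class group terms. By reflection, both are at most the rank attached to the odd member of the pair. Their total is therefore at most $2\gamma$.
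\end{proof}

We can now prove the remaining results from the introduction.

\begin{proof}[Proof of Theorem \ref{degree}]
By Theorem \ref{rank}, some $s$ has $r_s \geq (1 - O(\eta)) m$. Proposition \ref{upper} then gives
$$6[\Q(j) : \Q] = m \leq (1 + O(\eta)) (p/4 + 2\gamma),$$
which is the first claim. The relative class number $h^-$ of $K$ is divisible by $p^\gamma$, and $\log h^- \sim \frac{1}{4} p \log p$ by \cite[Theorem 4.20]{Was}. Hence $\gamma \leq (1/4 + o(1))p$, and $[\Q(j) : \Q] \leq (1/8 + o(1))p$. For large $p$, the integer $[K : \Q(j)]$ is therefore greater than 7.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Each element of $\Gal(\Q(t)/\Q(j))$ moves $t$ in the same way as a unique element of $S_3$. The actions of the two groups commute, so this cyclic Galois group embeds in $S_3$ and has order at most 3. By Theorem \ref{degree}, the integer $[K : \Q(t)]$ is at least $8/3$.
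\end{proof}

\begin{proof}[Proof of Corollary \ref{safe}]
When $(p-1)/2$ is an odd prime, the subfields of $K$ are $\Q$, $\Q(\sqrt{-p})$, $K^+$ and $K$. Theorem \ref{main} shows that $\Q(t)$ is one of the first two. If $x, y \in K^+$, then $t$ must be rational. Both $t$ and $1-t$ are then non-zero rational $p$-th powers, contradicting Wiles's theorem.
\end{proof}

\end{document}
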